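\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{hyp*}{Assumptions}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\na}{\nabla}
\newcommand{\cE}{\mathcal E}
\newcommand{\Var}{\operatorname{Var}}

\title{Doubly exponential relaxation time for the Fermi--Pasta--Ulam--Tsingou chain with heat baths at its ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ particles coupled through the potential $r^2/2+r^4/4$, with Langevin heat baths acting on the two end particles. When the baths have the same temperature, we prove that the $L^2$ relaxation time satisfies $\ln\ln\tau_N=\frac{\ln 3}{2}N+O(\ln N)$. The polynomial time scale of harmonic chains is thus destroyed by a quartic term of any strength. For arbitrary temperatures we prove the same lower bound in weighted total variation norms, together with an explicit upper bound on the time needed to reach the non-equilibrium steady state.
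\end{abstract}

\section{Introduction and overview}

Let $(P_t)_{t\geq0}$ be a Markov semigroup with invariant law $\mu$. When the noise acts in only a few directions, convergence to $\mu$ usually takes the hypocoercive form
\begin{equation}\label{hypoco}
\|P_t-\mu\|\leq M_0\,e^{-\lambda t},\qquad M_0>1 .
\end{equation}
Villani's memoir \cite{Villani}, and Monmarch\'e's generalized $\Gamma$ calculus \cite{Monmarche}, produce such bounds with computable constants. Both works point to the same test case (see \cite[\S9.2]{Villani}): a chain of $N$ anharmonic oscillators whose ends are in contact with heat baths, as introduced by Eckmann, Pillet and Rey-Bellet \cite{EPR}. The chain is a model of heat conduction, so one wants to know how the constants depend on $N$.

Qualitatively the question is well understood. If the interaction grows at least as fast as the pinning, there is a unique steady state and it is approached exponentially fast \cite{EPR,EH,RBT,Carmona,CEHR}. These proofs use compactness and give no control in $N$.

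The known polynomial rates concern simpler models. Monmarch\'e \cite[Section 4]{Monmarche} obtains a rate of order $N^{-2}$ for an overdamped chain. The homogeneous harmonic chain has a spectral gap of order $N^{-3}$, which impurities or disorder can make exponentially small \cite{BM}. Menegaki \cite{Menegaki} reached the rate $N^{-3}$ for anharmonic perturbations which vanish as $N$ grows. Recently Lu \cite{Lu} proved entropy decay on the time scale $N^3$, again under a perturbative condition. For the quartic chains of the qualitative theory, to our knowledge, the dependence on $N$ has not been bounded in either direction.

\bigskip

This paper answers the question for the standard example, the Fermi--Pasta--Ulam--Tsingou (FPUT) chain. Let $\tau_N$ be the time at which the $L^2$ norm of $P_t-\mu$ drops to $1/2$. For baths at the same temperature and $N$ large, we prove (Theorem~\ref{ThmEq}) that
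\[
\exp\big(10^{-3}\,3^{N/2}\big)\ \leq\ \tau_N\ \leq\ \exp\big(CN^2\,3^{N/2}\big).
\]
Hence \eqref{hypoco} cannot hold with constants that are polynomial, or even exponential, in $N$. For different temperatures the lower bound persists in weighted total variation norms, and we give an explicit, larger, upper bound (Theorem~\ref{ThmNeq}).

The number $3^{N/2}$ has a simple origin. At high energy, a bond oscillating with relative amplitude $\varepsilon$ exerts a force of relative size $\varepsilon^3$ on the next particle. The middle of the chain can therefore carry a periodic motion, called a breather, whose amplitude is cubed at each of the $N/2$ steps leading to a bath. In Section~\ref{SecLower} we build a distorted energy which shows that this motion survives the thermal agitation. In Section~\ref{SecUpper} we prove that nothing relaxes much more slowly.

\bigskip

Several ingredients come from earlier work. The breather we use is a finite version of the even mode of Page \cite{Page}; see \cite{FG} for its stability and its superexponential tails, and \cite{YD} for existence proofs. Its linearization is the Hill equation studied by Yoshida \cite{Yoshida}, for which we use an invariant of Lewis type \cite{Lewis}. Slow cooling of FPUT chains due to breathers was observed numerically in \cite{PLL}. The closest rigorous work is that of Hairer and Mattingly \cite{HM}. They use breathers to rule out a spectral gap when the pinning dominates the interaction, which is the regime opposite to ours.

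For the upper bounds, we make quantitative the high energy scaling of Rey-Bellet and Thomas \cite{RBT}. We combine it with the anisotropic time scaling for chains of differential equations \cite{DM}, coupling by change of measure \cite{GW}, the overlap argument of \cite{LS} and the Lyapunov method of \cite{BBCG}.

\subsubsection*{General notations and conventions}

The letter $C$ denotes a positive constant, which may change from line to line and depends only on the number $K_0$ fixed below. We write $A\asymp B$ when $B/C\leq A\leq CB$. The Euclidean and supremum norms are $|\cdot|$ and $|\cdot|_\infty$. Powers of vectors, and products written without a dot, are taken componentwise. For probability measures, $\mu f=\int f\,\dd\mu$ and $\|\nu-\nu'\|_{TV}=\sup_S|\nu(S)-\nu'(S)|$.

\section{A chain of particles between two baths}

\subsection{Settings}

For $z=(q,p)\in\R^N\times\R^N$, with $q_0=q_{N+1}=0$, let
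\[
W(r)=\frac{r^2}2+\frac{r^4}4,\qquad U(q)=\sum_{i=0}^N W(q_{i+1}-q_i)+\frac a2|q|^2,\qquad H(z)=\frac{|p|^2}{2}+U(q).
\]
We study the diffusion $(Z_t)_{t\geq0}$ with generator
\[
L=L_H+\sum_{b\in\{1,N\}}\gamma_b\big(T_b\,\partial_{p_b}^2-p_b\,\partial_{p_b}\big),\qquad L_H=p\cdot\na_q-\na U\cdot\na_p .
\]

\begin{hyp*}
We have $N\geq8$. For some fixed $K_0\geq1$, the pinning satisfies $0\leq a\leq K_0$, and the frictions $\gamma_b$ and temperatures $T_b$ lie in $[1/K_0,K_0]$.
\end{hyp*}

Since $LH=\sum_b\gamma_b(T_b-p_b^2)$, the process does not explode, and its semigroup satisfies
\begin{equation}\label{balance}
P_tH(z)+\sum_b\gamma_b\,\E_z\int_0^tp_b(s)^2\,\dd s=H(z)+t\sum_b\gamma_bT_b .
\end{equation}
If $T_1=T_N=T$, the Gibbs law $\mu\propto e^{-H/T}$ is invariant, and the adjoint of $P_t$ in $L^2(\mu)$ is $P_t$ conjugated by the flip $p\mapsto-p$. In this case we set
\[
\tau_N=\inf\big\{t\geq0:\ \|P_t-\mu\|_{L^2(\mu)\to L^2(\mu)}\leq\tfrac12\big\}.
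\]
For general temperatures the invariant law $\mu$ is not explicit, and we use weighted norms. A \emph{weight} is a non-decreasing unbounded function $\psi:\R_+\to[1,\infty)$ such that $\ln\psi$ is Lipschitz. Examples are $1+s$ and the exponential weights of \cite{RBT,CEHR}. We set
\[
\|P_t-\mu\|_\psi=\sup_{z,f}\frac{|P_tf(z)-\mu f|}{\psi(H(z))},\qquad \tau_N^\psi=\inf\big\{t\geq0:\ \|P_t-\mu\|_\psi\leq\tfrac12\big\},
\]
where $f$ ranges over the bounded measurable functions with $|f|\leq\psi(H)$.

\subsection{Main results}

\begin{thm}\label{ThmEq}
Suppose $T_1=T_N$. There exist $C$ and $N_0$, depending only on $K_0$, such that for all $N\geq N_0$,
\[
\exp\big(10^{-3}\,3^{N/2}\big)\leq\tau_N\leq\exp\big(CN^2\,3^{N/2}\big).
\]
In particular, $\ln\ln\tau_N=\frac{\ln3}2N+O(\ln N)$.
\end{thm}

\begin{thm}\label{ThmNeq}
For arbitrary temperatures the process has a unique invariant law $\mu$, and the following holds.
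\begin{enumerate}
\item For every weight $\psi$ and all $N\geq N_0(K_0,\psi)$, we have $\tau_N^\psi\geq\exp(10^{-3}\,3^{N/2})$.
\item For $\psi(s)=1+s$, with $\Sigma_N=\exp(CN^2\,3^{N/2})$, we have
\[
\tau_N^\psi\leq\Sigma_N\exp\big(\Sigma_N|T_1-T_N|^2\big).
\]
\end{enumerate}
\end{thm}

\textbf{Remark:} A bound \eqref{hypoco} implies that the relaxation time is at most $\ln(2M_0)/\lambda$. Conversely, in $L^2(\mu)$, \eqref{hypoco} holds with $M_0=2$ and $\lambda=\ln2/\tau_N$. A contraction of the relative entropy implies the same contraction of the variance, by linearization. So the lower bound of Theorem~\ref{ThmEq} also applies to entropic estimates such as those of \cite{Monmarche}.

\bigskip

\textbf{Remark:} Replacing $r^4/4$ by $\beta r^4/4$ amounts, after scaling $z$, to multiplying the temperatures by $\beta$. So Theorem~\ref{ThmEq} holds for every $\beta>0$. Moreover, \eqref{lowerT} below gives $\tau_N\geq\beta\exp(10^{-3}3^{N/2})$ for all $\beta\in(0,1]$, with $N_0$ independent of $\beta$. Even an anharmonicity of size $e^{-N}$ leads to a doubly exponential time.

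\bigskip

\textbf{Remark:} Three limitations should be noted. For a fixed non-zero temperature difference, the upper bound of Theorem~\ref{ThmNeq} is triply exponential and does not match the lower bound. The lower bounds concern the pair $(M_0,\lambda)$, and do not by themselves locate the spectrum of the non-normal operator $L$. Finally, they come from states of very high energy, and say nothing about typical thermal initial conditions.

\section{An almost conserved quantity}\label{SecLower}

This section contains the proofs of the lower bounds. Throughout, $N$ is large.

\subsection{A localized mode}

\begin{lem}\label{LemProfile}
For $M\geq2$ there exist $d_0\geq d_1\geq\dots\geq d_M>0$ such that, with $d_{-n}=d_n$ and $d_{\pm(M+1)}=0$,
\begin{equation}\label{profile}
d_n=d_{n-1}^3+2d_n^3+d_{n+1}^3\qquad\text{for }|n|\leq M .
\end{equation}
Moreover $\frac12\leq d_0\leq\frac23$, $d_n\leq10^{-3^{n-2}}$ for $n\geq2$, and $6\sum_{n\geq1}d_n^2\leq0.92$.
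\end{lem}

\begin{proof}
Consider the compact convex set
\[
\big\{x\in\R^M:\ \tfrac12\leq x_1\leq\tfrac35,\quad \tfrac1{10}\geq x_2\geq\dots\geq x_M\geq0\big\}.
\]
With $x_0=1$ and $x_{M+1}=0$, define on it
\[
\Psi_n(x)=\frac{x_{n-1}^3+2x_n^3+x_{n+1}^3}{2+2x_1^3},\qquad 1\leq n\leq M.
\]
The denominator lies in $[2.25,2.432]$. Hence $\Psi_1=1-(1-x_2^3)/(2+2x_1^3)$ lies in $[0.55,0.59]$, and $\Psi_2\leq0.219/2.25<0.1$. Also $\Psi_n$ is non-increasing in $n$. By Brouwer's theorem $\Psi$ has a fixed point $x$. Then $d_0=(2+2x_1^3)^{-1/2}$ and $d_n=d_0x_n$ solve \eqref{profile}, and $d_n\geq d_{n-1}^3>0$.

We have $d_2\leq1/15$. For $n\geq2$, the bound $d_n\leq d_{n-1}^3+3d_n^3$ gives $d_n\leq2d_{n-1}^3$, that is, $\sqrt2d_n\leq(\sqrt2d_{n-1})^3$. Since $\sqrt2d_2\leq1/10$, the decay follows. Finally, $s\mapsto s^2/(1+s^3)$ is increasing on $[0,1]$, so
\[
6\sum_{n\geq1}d_n^2\leq\frac{3x_1^2}{1+x_1^3}+6\Big(\frac1{225}+2\cdot10^{-6}\Big)\leq0.889+0.027 .\qedhere
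\]
\end{proof}

Take $M=\lfloor N/2\rfloor-2$ and choose $2M+2$ consecutive sites in $\{2,\dots,N-1\}$. We call them the \emph{core}. The two bonds joining the core to the rest of the chain are the \emph{junctions}. Label the inner bonds of the core by $n=-M,\dots,M$, and let $Dq\in\R^{2M+1}$ be the vector of their elongations. Our large parameter is
\begin{equation}\label{omega}
\omega=d_M^{-2},\qquad\text{which satisfies}\qquad\ln\omega\geq3^{N/2}/31 .
\end{equation}
In particular $C^N$ is negligible compared with any power of $\omega$.

Let $U_4(q)=\frac14\sum_n(Dq)_n^4$, $r_n=(-1)^nd_n$ and $u=D^Tr^3$. The matrix $DD^T$ is tridiagonal with entries $-1,2,-1$, so \eqref{profile} reads $Du=r$. Therefore
\[
\na U_4(u)=u,\qquad m:=|u|^2=\sum_nd_n^4\asymp1 .
\]
The vector $u$ is supported in the core, and equals $\pm\omega^{-3/2}$ at its two end sites. The Hessian of $U_4$ at $u$ is $\Lambda=3D^T\mathrm{diag}(d_n^2)D$, and $\Lambda u=3u$. We use the orthogonal decomposition
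\[
\R^N=\mathcal S\oplus\R u\oplus\mathcal F .
\]
Here $\mathcal S=\ker D$ consists of the vectors that are constant on the core. The space $\mathcal F$, of dimension $2M$, consists of the vectors supported in the core, with zero sum, and orthogonal to $u$. It is invariant under $\Lambda$.

\begin{lem}\label{LemSpectrum}
The eigenvalues of $\Lambda$ on $\mathcal F$ lie in $(0,0.92]$.
\end{lem}

\begin{proof}
They are positive because $\ker\Lambda=\mathcal S$. Split $\Lambda$ according to the bonds $n=0$, $n<0$ and $n>0$. The first part has rank one. The other two are non-negative, act on disjoint sets of sites, and each has trace $6\sum_{n\geq1}d_n^2\leq0.92$. By the min-max principle, at most one eigenvalue of $\Lambda$ exceeds $0.92$. This is the eigenvalue $3$ of $u$.
\end{proof}

\subsection{Hill's equation}

Let $\varphi$ solve $\varphi''+\varphi^3=0$ with $\varphi(0)=0$ and $\varphi'(0)=1$, and let $h$ be the first positive zero of $\varphi'$. Then $\varphi$ is odd, symmetric about $h$ and $4h$-periodic, and $\varphi'^2+\varphi^4/2=1$. The transverse vibrations of the breather obey
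\begin{equation}\label{hill}
X''+\lambda\varphi^2X=0,
\end{equation}
where $\lambda$ is an eigenvalue of $\Lambda$. Some of these eigenvalues are extremely small, so we need bounds that are uniform in $\lambda$.

\begin{lem}\label{LemHill}
For $\lambda\in(0,0.92]$ there exist a function $g_\lambda(\theta)$ and a quadratic form $Q_\lambda(\theta,X,Y)$ in $(X,Y)$, both smooth and $4h$-periodic in $\theta$, with the following properties. The constants do not depend on $\lambda$.
\begin{enumerate}
\item $g_\lambda''+\lambda\varphi^2g_\lambda=-\varphi$, and $|g_\lambda|+|g_\lambda'|+|g_\lambda''|\leq C$.
\item $\partial_\theta Q_\lambda+Y\partial_XQ_\lambda-\lambda\varphi^2X\partial_YQ_\lambda=0$, and the determinant of $Q_\lambda$ does not depend on $\theta$.
\item $Q_\lambda\asymp\lambda X^2+Y^2$, and
\[
|\partial_XQ_\lambda|\leq C\sqrt{\lambda Q_\lambda},\qquad|\partial_YQ_\lambda|\leq C\sqrt{Q_\lambda},\qquad|\partial_\theta Q_\lambda|\leq CQ_\lambda .
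\]
\end{enumerate}
\end{lem}

\begin{proof}
For $\lambda\in[0,0.92]$, let $\mathsf c$ and $\mathsf s$ be the solutions of \eqref{hill} with initial data $(1,0)$ and $(0,1)$. The functions $\varphi$ and $\varphi'$ solve \eqref{hill} with $\lambda=1$ and $\lambda=3$. Thus
\[
(\mathsf s'\varphi-\mathsf s\varphi')'=(1-\lambda)\varphi^3\mathsf s,\qquad(\mathsf c'\varphi'-\mathsf c\varphi'')'=(3-\lambda)\varphi^2\varphi'\mathsf c,
\]
and both brackets vanish at $0$. It follows that $\mathsf s/\varphi$ and $\mathsf c/\varphi'$ increase from $1$ on $(0,h)$. Evaluating the brackets at $h$ then gives $\mathsf s'(h)>0$ and $\mathsf c(h)>0$. By compactness in $\lambda$, we have $\mathsf c\asymp1$ on $[0,h]$, $\mathsf s(h)\asymp1$ and $\mathsf s'(h)\asymp1$. Since $\mathsf c'(\theta)=-\lambda\int_0^\theta\varphi^2\mathsf c$, we also have $|\mathsf c'|\leq C\lambda$ on $[0,h]$ and $-\mathsf c'(h)\asymp\lambda$.

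As $\mathsf s'(h)\asymp1$, the equation in 1 has a solution with $g_\lambda(0)=g_\lambda'(h)=0$, uniformly bounded in $\mathcal C^2([0,h])$. This solution is odd and symmetric about $h$, hence $4h$-periodic.

Now set
\[
\alpha=-\frac{\mathsf c(h)\mathsf c'(h)}{\mathsf s(h)\mathsf s'(h)}\asymp\lambda,\qquad Q_\lambda=(\mathsf cY-\mathsf c'X)^2+\alpha(\mathsf sY-\mathsf s'X)^2 .
\]
Wronskians are constant, which gives 2, with determinant $\alpha$. At $\theta=0$ and at $\theta=h$, the form has no $XY$ term. Equation \eqref{hill} is invariant under the reflections about these two points, and a conserved quantity is determined by its values at a single $\theta$. Hence
\[
Q_\lambda(-\theta,X,-Y)=Q_\lambda(\theta,X,Y)=Q_\lambda(2h-\theta,X,-Y).
\]
So $Q_\lambda$ is $2h$-periodic, and it suffices to check 3 on $[0,h]$. There, as a form in $(\sqrt\lambda X,Y)$, it has bounded coefficients and determinant $\alpha/\lambda\asymp1$. This gives the equivalence and the bounds on $\partial_XQ_\lambda$ and $\partial_YQ_\lambda$. The last bound then follows from 2.
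\end{proof}

\subsection{The distorted energy}

Write $q=\bar q+xu+\xi$ and $p=\bar p+yu+\eta$, with $\bar q,\bar p\in\mathcal S$ and $\xi,\eta\in\mathcal F$. For $(x,y)\neq0$, define an amplitude $A>0$ and a phase $\theta\in\R/4h\mathbb Z$ by
\[
x=A\varphi(\theta),\qquad y=A^2\varphi'(\theta).
\]
By convexity, $U(q)\geq U_4(q)\geq U_4(xu)=mx^4/4$. Therefore
\begin{equation}\label{HA}
H\geq mA^4/2 .
\end{equation}

Let $\Pi$ be the orthogonal projection on $\mathcal F$ and $w=\Pi D^Tr$, so that $|w|\leq C$. An index $k$ will denote a coordinate in an orthonormal eigenbasis of $\Lambda$ on $\mathcal F$, with eigenvalues $\lambda_k$. Set
\[
X_k=A\xi_k-w_k\,g_{\lambda_k}(\theta),\qquad Y_k=\eta_k-w_k\,g'_{\lambda_k}(\theta),\qquad Q=\sum_kQ_{\lambda_k}(\theta,X_k,Y_k),
\]
and define
\begin{equation}\label{defE}
\cE=\frac{|\bar p|^2}2+U(\bar q)+\omega^{-1/2}Q,\qquad J=1+\cE .
\end{equation}
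The first two terms of $\cE$ are the energy of a chain whose core is rigid. The last one measures the internal vibrations of the core. Its small coefficient makes it insensitive to forces of order one.

Since the sites $1$ and $N$ lie outside the core, \emph{neither $A$ nor $H-\cE$ depends on $p_1$ or $p_N$}. Both lower bounds rest on this fact and on the next computation.

\begin{lem}\label{LemMain}
On $\{\omega\leq A\leq2\omega\}$,
\[
|L_H\cE|\leq CN\omega^{-1/4}J^3,\qquad|L_HA|\leq CJ^{3/2}.
\]
\end{lem}

\begin{proof}
A dot above a letter denotes the action of $L_H$.

\emph{Size of the vibrations.} By Lemma~\ref{LemHill},
\[
A^2\,\xi\cdot\Lambda\xi=\sum_k\lambda_k(X_k+w_kg_{\lambda_k})^2\leq C(1+Q)\leq C\omega^{1/2}J .
\]
That is, $\sum_nd_n^2(D\xi)_n^2\leq C\omega^{-3/2}J$. Since $d_n\geq\omega^{-1/2}$ and $|x|\leq C\omega$, this gives
\begin{equation}\label{sizes}
|D\xi|\leq C\omega^{-1/4}J^{1/2},\qquad|x|\sum_nd_n(D\xi)_n^2\leq CJ .
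\end{equation}
As $\xi$ has zero sum on the core, $|\xi|\leq N|D\xi|$. Recall also that $|xu|\leq C\omega^{-1/2}$ at the ends of the core. So the elongations of a junction in the configurations $q$ and $\bar q$ differ by at most
\begin{equation}\label{junction}
CN\omega^{-1/4}J^{1/2}.
\end{equation}
Since $U(\bar q)\leq J$, both elongations are bounded by $CJ^{1/2}$.

\emph{The rigid part.} The derivative of $|\bar p|^2/2+U(\bar q)$ is $\bar p\cdot(\na U(\bar q)-\na U(q))$. The inner bonds do not contribute to it, because $D\bar p=0$. Neither does the pinning, because $\bar p\perp q-\bar q$. Among the other bonds, only the junctions have different elongations in $q$ and $\bar q$. There $W''\leq CJ$, and $|\bar p|\leq CJ^{1/2}$. By \eqref{junction}, this derivative is bounded by $CN\omega^{-1/4}J^2$.

\emph{Equations in the core.} Expanding $\na U_4(q)=D^T(xr+D\xi)^3$, we see that, up to an element of $\mathcal S$,
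\[
\na U(q)=x^3u+x^2\Lambda\xi+x\,(D^Tr+au)+\mathcal R,
\]
where
\[
\mathcal R=D^T\big(3xr(D\xi)^2+(D\xi)^3+D\xi\big)+a\xi+\mathcal R_0
\]
and $\mathcal R_0$ is the contribution of the junctions to the two end sites of the core. By the first step, $|\mathcal R|\leq CJ^{3/2}$. Hence
\[
\dot x=y,\qquad\dot y=-x^3+F,\qquad\dot\xi=\eta,\qquad\dot\eta=-x^2\Lambda\xi-xw+G,
\]
with $|F|\leq C(\omega+J^{3/2})$ and $|G|\leq CJ^{3/2}$. The first two equations are equivalent to
\[
\dot A=\frac{\varphi'(\theta)F}{2A},\qquad\dot\theta=A+\delta,\qquad\text{where }\ \delta=-\frac{\varphi(\theta)F}{2A^2}.
\]
This proves the bound on $L_HA$, and shows that $|\dot A/A|+|\delta|\leq C\omega^{-1}J^{3/2}$.

\emph{The vibrations.} Using the equation for $g_{\lambda_k}$, we find
\begin{align*}
\dot X_k&=AY_k+\frac{\dot A}A\,(X_k+w_kg_{\lambda_k})-\delta\,w_kg_{\lambda_k}',\\
\dot Y_k&=-A\lambda_k\varphi^2X_k+G_k-\delta\,w_kg_{\lambda_k}'' .
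\end{align*}
In $\dot Q$, the leading terms of $\dot\theta$, $\dot X_k$ and $\dot Y_k$ cancel, by item 2 of Lemma~\ref{LemHill}. Item 3 and the Cauchy--Schwarz inequality bound the other terms:
\[
|\dot Q|\leq C\sqrt Q\,|G|+C\big(|\dot A/A|+|\delta|\big)(1+Q)\leq C\omega^{1/4}J^2+C\omega^{-1/2}J^{5/2}.
\]
Multiplying by $\omega^{-1/2}$ and adding the rigid part concludes the proof.
\end{proof}

\subsection{Proofs of the lower bounds}

\begin{proof}[Proof of the lower bound in Theorem~\ref{ThmEq}]
Fix a non-zero smooth function $\chi$ supported in $(1,2)$, and let
\[
f=\chi(A/\omega)\exp\Big(\frac{H-\cE}{2T}\Big).
\]
This function does not depend on $p_1$ or $p_N$, so $f(Z_t)-f(Z_0)=\int_0^tL_Hf(Z_s)\,\dd s$. Start the process from $\mu$ and condition on $Z_0$. With norms in $L^2(\mu)$, we get $\|P_tf-f\|\leq t\|L_Hf\|$.

We have $f^2e^{-H/T}=\chi^2(A/\omega)e^{-\cE/T}$. Since $L_HH=0$, Lemma~\ref{LemMain} gives
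\[
|L_Hf|^2e^{-H/T}\leq C(1+T^{-2})N^2\omega^{-1/2}J^6e^{-\cE/T}\,\mathbf 1_{\{\omega\leq A\leq2\omega\}} .
\]
Fix $(x,y)$, and let $\mathcal Z$ be the integral of $e^{-\cE/T}$ over the other $2N-2$ variables. In these variables $\cE$ is convex, with minimum $0$. A dilation by a factor $2$ about the minimum gives $\int e^{-\cE/2T}\leq4^N\mathcal Z$. As $J^6\leq Ce^{\cE/2T}$, we obtain $\int J^6e^{-\cE/T}\leq C4^N\mathcal Z$.

The determinants of the forms $Q_{\lambda_k}$ do not depend on $\theta$. So $\mathcal Z$ is proportional to $A^{-2M}$, and varies by a factor at most $2^N$ on $\{\omega\leq A\leq2\omega\}$. Integrating against $\dd x\,\dd y=2A^2\,\dd A\,\dd\theta$, we conclude that $f\in L^2(\mu)$ and
\[
\|L_Hf\|\leq C^N(1+T^{-1})\,\omega^{-1/4}\|f\| .
\]

An integration by parts, with $q\cdot\na U\geq2U$, gives $\mu H\leq NT$. By \eqref{HA}, the support of $f$ thus has probability at most $1/100$. Hence $\|f-\mu f\|\geq0.9\|f\|$. It follows that $\|P_tf-\mu f\|>\frac12\|f-\mu f\|$ as long as $t\|L_Hf\|<0.45\|f\|$. Therefore
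\begin{equation}\label{lowerT}
\tau_N\geq C^{-N}\min(1,T)\,\omega^{1/4},
\end{equation}
and no lower bound on $T$ has been used. We conclude with \eqref{omega}.
\end{proof}

Out of equilibrium we argue along trajectories. The next result says that a state of huge energy can lose almost none of it for a doubly exponential time.

\begin{prop}\label{PropTrap}
For arbitrary temperatures and $N$ large, there is a state $z$ with $H(z)\geq m\omega^4/2$ such that
\[
\mathbb P_z\big(H(Z_t)\geq H(z)-\omega^{-1/20}\ \text{ for all }t\leq\omega^{1/21}\big)\geq0.99 .
\]
\end{prop}

\begin{proof}
Choose $z$ with $A=3\omega/2$ and $\cE=0$. Let $\sigma$ be the minimum of $\omega^{1/21}$, of the exit time of $A$ from $(\omega,2\omega)$, and of the first time at which $\cE=\omega^{1/20}$. Before $\sigma$, Lemma~\ref{LemMain} gives $|L_H\cE|\leq CN\omega^{-1/10}$ and $|L_HA|\leq C\omega^{3/40}$. The process $A(Z_t)$ has no martingale part, so it cannot leave $(\omega,2\omega)$ by the time $\sigma$. Moreover
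\[
L\cE=L_H\cE+\sum_b\gamma_b(T_b-p_b^2)\leq C,
\]
so that $\E_z\,\cE(Z_\sigma)\leq C\omega^{1/21}$. By Markov's inequality, $\sigma=\omega^{1/21}$ with probability at least $1-C\omega^{1/21-1/20}\geq0.99$.

The process $(H-\cE)(Z_t)$ has no martingale part either, and its derivative is $-L_H\cE$. For $t\leq\sigma$ we thus have
\[
H(Z_t)\geq(H-\cE)(Z_t)\geq H(z)-CN\omega^{1/21-1/10}\geq H(z)-\omega^{-1/20}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of item 1 of Theorem~\ref{ThmNeq}]
Take $z$ as above, $E=H(z)-\omega^{-1/20}$ and $f=\psi(E)\mathbf 1_{\{H\geq E\}}$. Then $|f|\leq\psi(H)$. Let $t\leq\omega^{1/21}$. By \eqref{balance}, $\mathbb P_0(H(Z_t)\geq E)\leq Ct/E\leq0.01$. Since $\ln\psi$ is Lipschitz and $\psi$ is unbounded, for $N$ large,
\[
P_tf(z)-P_tf(0)\geq0.98\,\psi(E)\geq0.9\,\psi(H(z))>\tfrac12\big(\psi(H(z))+\psi(0)\big).
\]
This forces $\|P_t-\mu\|_\psi>1/2$. Hence $\tau_N^\psi\geq\omega^{1/21}$, and we conclude with \eqref{omega}. The existence of $\mu$ is proved in Section~\ref{SecNeq}.
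\end{proof}

\section{Hypocoercivity with explicit constants}\label{SecUpper}

The upper bounds come from two estimates, both valid for arbitrary temperatures. In them,
\[
E_0=\exp\big(KN3^{N/2}\big),
\]
where $K$ is a large enough constant depending only on $K_0$.

\begin{prop}\label{PropDrift}
There is $\varepsilon\in[1/E_0,1/2]$ such that $P_1H\leq(1-\varepsilon)H+\varepsilon E_0$.
\end{prop}

\begin{prop}\label{PropOverlap}
If $E\geq E_0$, $H(z)\leq E$ and $|z-z'|_\infty\leq E^{-15N}$, then
\[
\|P_1(z,\cdot)-P_1(z',\cdot)\|_{TV}\leq\tfrac1{10}.
\]
\end{prop}

\subsection{Dissipation of energy}

For $\varpi\geq1$, let $H_\varpi(q,p)=\varpi^{-4}H(\varpi q,\varpi^2p)$. We first show that the ends of the isolated chain cannot stay too still.

\begin{lem}\label{LemObs}
There is $\varepsilon_0\in[\exp(-CN3^{N/2}),1]$ such that, for all $\varpi\geq1$, every solution of Hamilton's equations for $H_\varpi$ with energy $1$ satisfies $\int_0^1(p_1^2+p_N^2)\,\dd t\geq\varepsilon_0$.
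\end{lem}

\begin{proof}
Put $\rho_i=q_{i+1}-q_i$, $\tilde q_i=\sqrt a\,q_i/\varpi$, $p_0=p_{N+1}=0$ and $\phi(\rho)=\varpi^{-2}\rho+\rho^3$. Then
\begin{equation}\label{scaled}
\dot\rho_i=p_{i+1}-p_i,\qquad\dot{\tilde q}_i=\frac{\sqrt a}{\varpi}\,p_i,\qquad\dot p_i=\phi(\rho_i)-\phi(\rho_{i-1})-\frac{\sqrt a}{\varpi}\,\tilde q_i ,
\end{equation}
and all these variables are bounded by $2$. On the complex polydisc of radius $3$, this vector field is bounded by $C$ and $C$-Lipschitz for $|\cdot|_\infty$. So the solution extends holomorphically to the strip $|\mathrm{Im}\,t|<1/C$, where it is bounded by $3$.

Write $\|\cdot\|$ for the supremum over $[0,1]$. Suppose that $g$ is holomorphic and bounded by $6$ in this strip, and that $\|g\|\leq e^{-\ell}$ with $\ell\geq1$. Its $k$-th Chebyshev coefficient on $[0,1]$ is bounded by $\min(2e^{-\ell},Ce^{-k/C})$. The derivative of the $k$-th Chebyshev polynomial of $[0,1]$ is bounded by $2k^2$. Summing over $k$ gives
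\begin{equation}\label{cheb}
\|\dot g\|\leq C\ell^3e^{-\ell}.
\end{equation}

Suppose now that $\|p_{i-1}\|,\|p_i\|\leq e^{-\ell}$, with $\ell$ large. By \eqref{scaled} and \eqref{cheb}, the oscillation of $\phi(\rho_i)$ on $[0,1]$ is at most $C\ell^3e^{-\ell}$. Since $|\phi(\rho)-\phi(\rho')|\geq|\rho-\rho'|^3/4$, the oscillation of $\rho_i$ is at most $C\ell e^{-\ell/3}$. Applying \eqref{cheb} to $\rho_i-\rho_i(0)$, we obtain
\begin{equation}\label{step}
\|p_{i+1}\|\leq C\ell^4e^{-\ell/3}.
\end{equation}
The same argument works from right to left.

Let $\ell_j=K'N(2\cdot3^j-2^j)$, so that $\ell_{j+1}/3-\ell_j=K'N2^j/3$. If the constant $K'$ is large enough, the right-hand side of \eqref{step} for $\ell=\ell_{j+1}$ is at most $e^{-\ell_j}$. Let $j_*=\lceil N/2\rceil-1$, and assume that $\|p_1\|,\|p_N\|\leq e^{-\ell_{j_*}}$. By induction from both ends, $\|p_i\|\leq e^{-K'N}$ for all $i$.

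On the other hand, the potential $U_\varpi$ of $H_\varpi$ satisfies $q\cdot\na U_\varpi\geq2U_\varpi=2-|p|^2$. Hence
\[
\frac{\dd}{\dd t}(q\cdot p)\leq2|p|^2-2\leq-1\qquad\text{on }[0,1].
\]
This is impossible, because $|q\cdot p|\leq2N^2e^{-K'N}<1/2$. So $\max(\|p_1\|,\|p_N\|)>e^{-\ell_{j_*}}$. As $|\dot p_b|\leq C$, the integral in the statement is at least $e^{-3\ell_{j_*}}/C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropDrift}]
Let $I_t=\int_0^t(p_1^2+p_N^2)\,\dd s$, and let $\varpi=H(z)^{1/4}\geq1$. The rescaled process $(\varpi^{-1}q(t/\varpi),\varpi^{-2}p(t/\varpi))$ solves \eqref{scaled}, with frictions $\gamma_b/\varpi$ and noise amplitudes $\sqrt{2\gamma_bT_b}\,\varpi^{-5/2}$ added at the ends. With probability at least $1/2$, its two Brownian motions are bounded by $C$ on $[0,1]$. On this event, if $\varpi$ is large, Gronwall's lemma shows that the variables in \eqref{scaled} stay within $C/\varpi$ of the Hamiltonian trajectory with the same starting point. By Lemma~\ref{LemObs},
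\begin{equation}\label{window}
\E_zI_{1/\varpi}\geq\frac{\varepsilon_0}8\,\frac{H(z)}{\varpi}\qquad\text{whenever }H(z)\geq E_1:=C\varepsilon_0^{-2}.
\end{equation}

Define stopping times by $\sigma_0=0$ and $\sigma_{k+1}=\sigma_k+\max(H(Z_{\sigma_k}),E_1)^{-1/4}$. They tend to infinity, and we may assume that their increments are at most $1/2$. Apply \eqref{window} at each $\sigma_k<1/2$, using the strong Markov property, and sum. This gives
\[
\E_zI_1\geq\frac{\varepsilon_0}{16}\Big(\E_z\inf_{t\leq1}H(Z_t)-E_1\Big).
\]
The martingale part of $H(Z_t)$ has bracket at most $CI_t$. By It\^o's formula and Doob's inequality, $\E_z\inf_{t\leq1}H(Z_t)\geq H(z)-C-C\,\E_zI_1$. Thus $\E_zI_1\geq\varepsilon_0(H(z)-E_1-C)/C$. Inserting this in \eqref{balance} proves the claim, with $\varepsilon=\varepsilon_0/C$ and any $E_0\geq C\varepsilon_0^{-2}$.
\end{proof}

\subsection{Short time regularization}

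\begin{proof}[Proof of Proposition~\ref{PropOverlap}]
Order the $n=2N$ coordinates as $(p_1,q_1,\dots,p_N,q_N)$, and let $\mathbf b$ be the drift. The matrix $(\partial_j\mathbf b_k)_{k,j}$ has at most four non-zero entries in each row, and vanishes below its first subdiagonal. Each subdiagonal entry $\alpha_k=\partial_k\mathbf b_{k+1}$ is either $1$ or a value of $W''$, so $1\leq\alpha_k(z)\leq E$. Within distance $1$ of $z$, the components of $\mathbf b$ and their first two derivatives are bounded by $CE$. In this proof all distances and operator norms refer to $|\cdot|_\infty$.

Let $Z$ and $Z'$ start from $z$ and $z'$ and be driven by the same Brownian motions. We add a force $v(t)$ to the first coordinate of $Z'$. The difference $\Delta=Z'-Z$ solves $\dot\Delta=B(t)\Delta+v\,e_1$, where $B(t)$ is the average of the Jacobian matrix of $\mathbf b$ over the segment $[Z_t,Z_t']$.

\emph{One step.} Consider a time interval of length $t\leq E^{-5}$. Rescale it to $s\in[0,1]$, and set
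\[
\zeta_k=\frac{\Delta_k}{\alpha_1(z)\cdots\alpha_{k-1}(z)\,t^{k-1}},\qquad\|\Delta\|_t=|\zeta|_\infty\geq|\Delta|_\infty .
\]
As long as $Z$ and $Z'$ stay within $E^{-2}$ of $z$, we have
\[
\zeta'=S\zeta+t\,v\,e_1+R(s)\zeta,\qquad(S\zeta)_k=\zeta_{k-1},\quad(S\zeta)_1=0,\qquad|R(s)|\leq C/E .
\]
Indeed, each subdiagonal entry of $B(t)$ differs from $\alpha_k(z)\geq1$ by at most $CE\cdot E^{-2}$. An entry $(k,j)$ with $j\geq k$ is multiplied by at most $t(Et)^{j-k}\leq t$.

Fix a smooth function $\chi$, equal to $1$ near $0$ and to $0$ near $1$, with $|\chi^{(j)}|\leq C^{j+1}j!^2$. Put
\[
\bar\zeta_n(s)=\chi(s)\sum_{j<n}\zeta_{n-j}(0)\frac{s^j}{j!},\qquad\bar\zeta_k=\bar\zeta_n^{(n-k)},\qquad t\,v=\bar\zeta_n^{(n)} .
\]
Then $\bar\zeta$ solves the equation with $R=0$, starts at $\zeta(0)$ and ends at $0$. Both $|\bar\zeta|_\infty$ and $|tv|$ are at most $\kappa|\zeta(0)|_\infty$, with $\kappa=(Cn)^{2n}$. By Gronwall's lemma and the size of $E_0$,
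\[
|\zeta-\bar\zeta|_\infty\leq\frac{C\kappa}{E}\,|\zeta(0)|_\infty\leq2^{-n-2}|\zeta(0)|_\infty .
\]
Since $\|\cdot\|_{t/2}\leq2^n\|\cdot\|_t$, the final value of $\|\Delta\|_{t/2}$ is at most one quarter of the initial value of $\|\Delta\|_t$.

\emph{Iteration.} Apply this step on consecutive intervals of lengths $t_j=2^{-j}E^{-5}$, $j\geq0$. Switch the force off for good if $Z$ reaches distance $E^{-2}/2$ from $z$. The force is then adapted. Initially $\|\Delta\|_{t_0}\leq E^{5n}E^{-15N}=E^{-5N}$, and $\kappa\leq E$. So, by induction and continuity, $|\Delta|_\infty\leq2\kappa E^{-5N}<E^{-2}/2$ while the force is on. Moreover
\[
\int v^2\,\dd t\leq\sum_{j\geq0}\frac{\kappa^2\,16^{-j}E^{-10N}}{t_j}\leq\frac1E .
\]
The drift of $Z$ is at most $CE$ near $z$. Hence, with probability at least $0.99$, the force is not switched off before the time $t_\infty=2E^{-5}$, and then $Z'_{t_\infty}=Z_{t_\infty}$. By Girsanov's theorem and Pinsker's inequality, the law of $Z'_{t_\infty}$ is within $CE^{-1/2}$ of $P_{t_\infty}(z',\cdot)$ in total variation. This proves the bound at time $t_\infty$, hence at time $1$.
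\end{proof}

\subsection{Equal temperatures}

\begin{proof}[Proof of the upper bound in Theorem~\ref{ThmEq}]
Write $P=P_1$ and take $f\in L^2(\mu)$. Set $g=Pf$, $v=Pf^2-(Pf)^2$ and
\[
\mathcal D=\mu v=\Var_\mu f-\Var_\mu g .
\]
We shall prove that $\Var_\mu g\leq E_0^{CN}\mathcal D$.

\emph{A local inequality.} The set $\Omega=\{H\leq5E_0\}$ is convex and has diameter at most $CE_0$. Also $\mu(\Omega)\geq1/2$, since $\mu H\leq NT$. If $P(z,\cdot)$ and $P(z',\cdot)$ have a common part of mass at least $1/2$, then integrating
\[
|g(z)-g(z')|^2\leq2|f-g(z)|^2+2|f-g(z')|^2
\]
against this part gives $|g(z)-g(z')|^2\leq4v(z)+4v(z')$. For $z,z'\in\Omega$, let $z_j=z+\frac jn(z'-z)$. By Proposition~\ref{PropOverlap}, for a fixed integer $n\leq E_0^{CN}$, the last bound applies to each pair $z_j,z_{j+1}$. Hence
\[
|g(z)-g(z')|^2\leq8n\sum_{j=0}^nv(z_j).
\]
Denote the density of $\mu$ by $\mu$ too. Since $H$ is convex, $\mu(z)\mu(z')\leq\mu(0)\mu(z_j)$. We integrate over $\Omega^2$. In the $j$-th term, we replace by $z_j$ whichever of the variables $z,z'$ has coefficient at least $1/2$ in $z_j$. This costs a factor at most $4^N$. With $g_\Omega$ the $\mu$-mean of $g$ on $\Omega$, we get
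\[
\int_\Omega(g-g_\Omega)^2\,\dd\mu\leq8n(n+1)\,4^N\mu(0)|\Omega|\,\mathcal D .
\]
By convexity $\Omega\subset5E_0\cdot\{H\leq1\}$, so $\mu(0)|\Omega|\leq e^{1/T}(5E_0)^{2N}$. Therefore
\begin{equation}\label{local}
\int_\Omega(g-g_\Omega)^2\,\dd\mu\leq E_0^{CN}\mathcal D .
\end{equation}

\emph{High energies.} The Markov operator $\mathsf M=PP^*$ is reversible. Since $H$ is even in $p$, Proposition~\ref{PropDrift} also holds for $P^*$. So $\mathsf MH\leq(1-\varepsilon)H+2\varepsilon E_0$. For $V=H+E_0$, this gives
\[
1-\frac{\mathsf MV}{V}\geq\varepsilon\,\frac{H-2E_0}{H+E_0}\geq\frac\varepsilon2-\frac{5\varepsilon}2\mathbf 1_\Omega .
\]
By reversibility and the Cauchy--Schwarz inequality, $\mu(\tilde g\,\mathsf M\tilde g)\leq\mu(\tilde g^2\,\mathsf MV/V)$ for all $\tilde g\in L^2(\mu)$. Taking $\tilde g=g-g_\Omega$, we obtain
\[
\frac\varepsilon2\Var_\mu g\leq\mu\big(g\,(1-\mathsf M)g\big)+\frac{5\varepsilon}2\int_\Omega(g-g_\Omega)^2\,\dd\mu .
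\]
With $\mathsf N=P^*P$, the first term on the right equals $\mu(f\,(\mathsf N-\mathsf N^2)f)$. Since $0\leq\mathsf N\leq1$, it is at most $\mu(f\,(1-\mathsf N)f)=\mathcal D$. Together with \eqref{local}, this gives $\Var_\mu g\leq E_0^{CN}\mathcal D$. By iteration,
\begin{equation}\label{L2decay}
\|P_t-\mu\|^2_{L^2(\mu)\to L^2(\mu)}\leq\big(1+E_0^{-CN}\big)^{-\lfloor t\rfloor},
\end{equation}
which is the claimed bound.
\end{proof}

\subsection{Different temperatures}\label{SecNeq}

\begin{proof}[End of the proof of Theorem~\ref{ThmNeq}]
We compare the chain with an auxiliary one, in which the right bath has temperature $T_1$ and friction $\gamma_N'=\gamma_NT_N/T_1$. The two chains have the same noise. The auxiliary one, with semigroup $P_t'$, has the Gibbs law $\mu'$ at temperature $T_1$ as its invariant law. We choose $K$ so that the previous results apply to both chains.

\emph{Mixing of the auxiliary chain.} Let $E=8E_0$ and $H(z)\leq E$. Let $\nu$ be $\mu'$ conditioned on the $|\cdot|_\infty$-ball of radius $E^{-15N}$ around $z$. On this ball $H\leq2E$, and the normalizing constant of $\mu'$ is at most $(2\pi T_1)^N$. So $\dd\nu/\dd\mu'\leq e^{CE}$. By \eqref{L2decay}, there is an integer $t_*$, independent of $z$ and with $2E_0\leq t_*\leq E_0^{CN}$, such that $\|\nu P'_{t_*}-\mu'\|_{TV}\leq1/10$. By Proposition~\ref{PropOverlap},
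\begin{equation}\label{auxmix}
\|P'_{t_*}(z,\cdot)-\mu'\|_{TV}\leq\tfrac15\qquad\text{whenever }H(z)\leq8E_0 .
\end{equation}

\emph{Change of measure.} By Girsanov's theorem and \eqref{balance}, for such $z$, the relative entropy of $P'_{t_*}(z,\cdot)$ with respect to $P_{t_*}(z,\cdot)$ is at most
\[
\frac{(\gamma_N'-\gamma_N)^2}{4\gamma_NT_N}\,\E_z'\int_0^{t_*}p_N^2\,\dd t\leq\mathcal K:=C|T_1-T_N|^2\,t_* .
\]
If $\mu'(S)\geq1/2$, then $P'_{t_*}(z,S)\geq3/10$ by \eqref{auxmix}. The entropy inequality
\[
P'_{t_*}(z,S)\ln\frac1{P_{t_*}(z,S)}\leq\mathcal K+\ln2
\]
then gives $P_{t_*}(z,S)\geq\vartheta:=\exp(-\frac{10}3(\mathcal K+\ln2))$. This applies to every Borel set or to its complement. Hence
\begin{equation}\label{doeblin}
\|P_{t_*}(z,\cdot)-P_{t_*}(z',\cdot)\|_{TV}\leq1-\vartheta\qquad\text{whenever }H(z),H(z')\leq8E_0 .
\end{equation}

\emph{Harris' argument.} We follow \cite{HMHarris}. Proposition~\ref{PropDrift} gives $P_{t_*}H\leq H/4+E_0$. Let $\delta=\vartheta/(4E_0)$ and $s=H(z)+H(z')$, and consider the distance
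\[
\mathsf d(z,z')=(1+\delta s)\mathbf 1_{\{z\neq z'\}} .
\]
Take a maximal coupling of $P_{t_*}(z,\cdot)$ and $P_{t_*}(z',\cdot)$, for $z\neq z'$. If $s\leq8E_0$, then by \eqref{doeblin} the mean distance is at most $1-\vartheta/2+\delta s/4$. If $s>8E_0$, it is at most $1+\delta s/2$, and $\delta s>2\vartheta$. In both cases it is at most $(1-\vartheta/3)\,\mathsf d(z,z')$.

Thus $P_{t_*}$ contracts the Wasserstein distance associated with $\mathsf d$. This is a complete weighted total variation distance on the laws with finite mean energy. So $P_{t_*}$ has a fixed point $\mu$, with $\mu H\leq4E_0/3$, which attracts every point mass. It follows that $\mu$ is the unique invariant law of $P_{t_*}$, and hence of the semigroup.

A function with $|f|\leq1+H$ is $(2/\delta)$-Lipschitz for $\mathsf d$, and $\int\mathsf d(z,\cdot)\,\dd\mu\leq2(1+H(z))$. For $\psi(s)=1+s$ we therefore have
\[
\|P_{kt_*}-\mu\|_\psi\leq\frac4\delta\Big(1-\frac\vartheta3\Big)^k .
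\]
Hence $\tau_N^\psi\leq t_*\lceil3\vartheta^{-1}\ln(8/\delta)\rceil$. Since $t_*\leq\exp(CN^23^{N/2})$ and $\vartheta^{-1}\leq C\exp(C|T_1-T_N|^2t_*)$, this proves item 2.
\end{proof}

\end{document}
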